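# Optimal Hardness Amplification for Exponentially Hard Functions in NP

Claude

*Autonomous unpublished manuscript*

## Abstract

We study hardness amplification inside NP. We show that if some balanced function in NP is $1/\mathrm{poly}(n)$-hard for circuits of size $2^{\Omega(n)}$, then some function in NP is $(1/2-2^{-\Omega(n)})$-hard for circuits of size $2^{\Omega(n)}$. Both exponents are optimal up to constant factors. This answers a question of Healy, Vadhan and Viola (STOC 2004). Earlier proofs rely on pseudorandom generators for branching programs or combinatorial rectangles, and reach advantage $2^{-n/\mathrm{polylog}\,n}$.

Our proof needs no such generator. Following the approach of Bhaskara, Desai and Srinivasan to combinatorial shapes, we start from the one-sided guarantee of an expander walk and interpolate to reach an exact target. The main new lemma shows that the interpolation can be done monotonically, which keeps the resulting function in NP.

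## 1 Introduction

Applications of computational hardness often need a function whose value on a random input is essentially unpredictable. It is far more plausible that efficient algorithms merely err on a noticeable fraction of inputs. Hardness amplification derives the first kind of hardness from the second. Its classical tool is Yao's XOR lemma, which takes the parity of many independent evaluations of a mildly hard function.

Independent evaluations make the input longer, and so weaken the conclusion when it is measured against the input length. Impagliazzo and Wigderson [IW97] removed this loss for exponentially hard functions by using correlated evaluations. Their function has $O(n)$ input bits and cannot be predicted with advantage $2^{-\Omega(n)}$.

These methods do not apply to NP, which is not known to be closed under parity. O'Donnell [O'D04] replaced parity by a monotone, noise-sensitive function, and obtained advantage about $1/\sqrt n$ from a balanced starting function. Healy, Vadhan and Viola [HVV06] derandomized his construction and used nondeterminism to combine exponentially many evaluations. From hardness against size $2^{\Omega(n)}$, they obtained advantage $2^{-\Omega(\sqrt n)}$. They left open whether $2^{-\Omega(n)}$ is achievable, and showed that it would follow from an optimal pseudorandom generator (PRG) for read-once branching programs.

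Why should a PRG be needed? A function that cannot be predicted with advantage $2^{-\Omega(n)}$ must be balanced to within $2^{-\Omega(n)}$. The known constructions end with an OR of many ANDs, each of $\Theta(n)$ hard bits. To balance the OR, one must know the probability of each AND to exponentially small *relative* error. An AND of this kind is a combinatorial rectangle, and the known PRGs for rectangles need a superlinear seed to achieve this accuracy.

**Our result.** We answer the question without constructing a better PRG.

**Theorem 1.1 (Main Result, informal).** *If NP contains a balanced function that is $1/\mathrm{poly}(n)$-hard for size $2^{\Omega(n)}$, then NP contains a function that is $(1/2-2^{-\Omega(n)})$-hard for size $2^{\Omega(n)}$.*

Only the constants in the exponents can be improved. Every function on $n$ bits has circuits of size $O(2^n)$, and some parity or its negation predicts it with advantage at least $2^{-n/2-1}$.

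The hypothesis is that of [HVV06], who also showed that balance is necessary for black-box proofs. It allows witnesses of any polynomial length. Hence it is not contradicted by the recently announced subexponential algorithms for 3-SAT (see [MIT26]).

**Related work:** Lu, Tsai and Wu [LTW07] improved the advantage to $2^{-\Omega(n^{2/3})}$ using PRGs for combinatorial rectangles. The nearly optimal generators for this class [GMRTV12, GY20, GKM15] lead to $2^{-n/\mathrm{polylog}\,n}$, which is the best previous bound we know of. Amplification against uniform algorithms is a separate line of work [Tre05].

Our starting point is the work of Bhaskara, Desai and Srinivasan [BDS12], who obtained optimal hitting sets for combinatorial shapes without an optimal PRG. We use two of their ideas. The first is to settle for a lower bound on the acceptance probability of a rectangle, which an expander walk provides cheaply [AFWZ95]. The second is to turn one-sided guarantees into an exact one, by moving in small steps from below a target to above it. Their target is a number of accepted coordinates, while ours is an acceptance probability.

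Much of the surrounding framework is borrowed as well. Recursive majority followed by an OR of ANDs is from [O'D04], and guessing the satisfied AND is from [HVV06]. The passage from circuits to noise in Section 5 follows [Imp95, NW94, IW97, HVV06]. Our treatment of atypical inputs resembles Berkowitz's slice functions [Ber82]. The new ingredients are the monotone calibration of Lemma 3.2, the sensitivity bound in Lemma 2.8, and the use of pairwise independence alone across the ANDs.

## 2 Notation and Preliminaries

**Definition 2.1 (Hardness).** A function $f:\{0,1\}^n\to\{0,1\}$ is *$\delta$-hard for size $s$* if every circuit with at most $s$ gates of fan-in two disagrees with $f$ on at least a $\delta$ fraction of inputs. It is *balanced* if it equals $1$ on exactly half of its inputs.

**Notation.** Logarithms are to base 2, and $\mathbb E g$ is the mean of $g$ on a uniform input. We assume throughout that $n$ is large in terms of all constants. An *array* is a matrix $y\in\{0,1\}^{h\times q}$. The *density* of a row is its fraction of ones, and $\bar y$ is the fraction of ones in the whole array. Arrays are ordered entrywise. To *raise* a bit is to change it from 0 to 1.

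**Definition 2.2 (Schemes).** A *scheme* with $K$ leaves and seed length $\ell$ consists of maps $X_1,\dots,X_K:\{0,1\}^\ell\to\{0,1\}^n$ and a *combiner* $\Phi:\{0,1\}^\ell\times\{0,1\}^K\to\{0,1\}$ that is monotone in its second argument. Its *output* on leaf functions $f_1,\dots,f_K$ is the function
$$g(\sigma)=\Phi\big(\sigma,f_1(X_1(\sigma)),\dots,f_K(X_K(\sigma))\big).$$
The scheme is *efficient* if $K\le\mathrm{poly}(n)$ and the $X_i$ and $\Phi$ are uniformly computable in time $\mathrm{poly}(n)$.

We analyze a scheme by running it on two lists of leaf functions and comparing the two outputs.

**Definition 2.3 (Separated pairs).** Boolean functions $g,g'$ on the same domain are *$(\varepsilon,\Delta)$-separated* if both means lie within $\varepsilon$ of $1/2$ and $\Pr_x[g(x)\ne g'(x)]\ge\Delta$.

We use the following known results.

**Theorem 2.4 (Hard-core measures [Imp95]).** *There is an absolute constant $c_0$ with the following property. Let $\varepsilon,\delta\in(0,1/2)$, and let $f$ be $\delta$-hard for size $s$. Then there is $\mu:\{0,1\}^n\to[0,1]$ with $\mathbb E\mu\ge\delta$ such that every circuit $P$ of size at most $(\varepsilon\delta)^{c_0}s$ satisfies*
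$$\big|\mathbb E_x\,\mu(x)(-1)^{f(x)+P(x)}\big|\le\varepsilon .$$

**Fact 2.5 (Pairwise independence).** *For $N\le 2^\ell$, one can generate $N$ pairwise independent uniform $\ell$-bit strings from $O(\ell)$ random bits. Each string is computable from the seed and its index in time $\mathrm{poly}(\ell)$.*

**Samplers.** We need a sampler that allows a different function at each sample point.

**Theorem 2.6 (Strong samplers [Zuc97, GUV09]).** *Fix a constant $a$. For all large $\ell$ and $\ell^{-a}\le\eta\le1/2$, there are a power of two $q$ with $\ell\le q\le \ell^{O_a(1)}$ and polynomial-time maps $S_1,\dots,S_q:\{0,1\}^{5\ell}\to\{0,1\}^\ell$ with the following properties. Each $S_v(\sigma)$ is uniform when $\sigma$ is uniform. Moreover, for all $g_1,\dots,g_q:\{0,1\}^\ell\to\{0,1\}$,*
$$\Pr_\sigma\Big[\Big|\frac1q\sum_{v}\big(g_v(S_v(\sigma))-\mathbb E g_v\big)\Big|>\eta\Big]\le 2^{-\ell}.$$

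This is the sampler form of an explicit strong extractor with source length $3\ell+1$, min-entropy $2\ell$, output length $\ell$, error $\eta$ and seed length $O(\log(\ell/\eta))$. Fewer than $2^{2\ell}$ source strings can deviate in each direction. XORing one further uniform string into all samples makes their marginals exactly uniform.

**Expanders.** A $(q,D,\lambda)$-expander is an undirected $D$-regular multigraph on $[q]$ whose normalized adjacency matrix has all nontrivial eigenvalues in $[-\lambda,\lambda]$.

**Fact 2.7 (Explicit expanders; see [HLW06]).** *For every constant $\lambda>0$ there is a power of two $D$ such that, for every power of two $q$, a $(q,D,\lambda)$-expander can be built in time $\mathrm{poly}(q)$.*

Part (a) of the next lemma is a standard estimate of the kind proved in [AFWZ95, BDS12]. Part (b) says that no single bit has much relative effect on the acceptance probability. Both are proved in the appendix.

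**Lemma 2.8 (Expander walks).** *Let $v_1,\dots,v_b$ be a random walk with uniform start on a $(q,D,\lambda)$-expander, where $\lambda\le1/200$. For a $b\times q$ array $y$, let $\varphi(y)=\Pr[y_{t,v_t}=1\text{ for all }t]$. Suppose the row densities $d_1,\dots,d_b$ of $y$ are all at least $0.35$.*

*(a) We have $\prod_t(d_t-0.01)\le\varphi(y)\le\prod_t(d_t+0.01)$.*

*(b) If $r$ is a positive integer with $\lambda^r\le 1/q$, then raising one bit of $y$ multiplies $\varphi(y)$ by at most $1+16\cdot 9^r/q$.*

**Masks.** Given $\mu:\{0,1\}^n\to[0,1]$, a *$\mu$-noisy copy* of $f$ is the random function obtained by flipping each value $f(x)$ independently with probability $\mu(x)/2$. If the queries of a scheme are suitably masked, a hard function may be replaced by independent noisy copies. We prove this in Section 5.

**Lemma 2.9 (Masking).** *There is an absolute constant $c_1$ with the following property. For $\log n\le b\le n/12$ and $M\le 2^{2b}$, there are masks $Y_1(\omega),\dots,Y_M(\omega)\in\{0,1\}^n$, where $\omega$ has $O(n^2/b)$ bits and $Y_i(\omega)$ is computable from $(i,\omega)$ in time $\mathrm{poly}(n)$.*

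*Let $f$ be balanced and $\delta$-hard for size $2^{c_1b}$, where $2^{-b}\le\delta<1/2$. Then there is $\mu$ with $\mathbb E\mu\ge\delta$ such that:*

*(a) The expected mean of a $\mu$-noisy copy of $f$ is within $2^{-3b-1}$ of $1/2$.*

*(b) Take any scheme with $M$ leaves whose combiner has circuit size at most $2^{3b}$, and put*
$$F(\sigma,\omega)=\Phi\Big(\sigma,\big(f(X_i(\sigma)\oplus Y_i(\omega))\big)_{i\le M}\Big).$$
*Define $\tilde F$ in the same way, with an independent $\mu$-noisy copy of $f$ at each leaf. Then every circuit $P$ of size at most $2^b$ satisfies $\Pr[P=F]\le\Pr[P=\tilde F]+2^{1-b}$. The probabilities are over a uniform input and the noise.*

## 3 Outline of the Construction

We first note that it is enough to produce one hard function of linear input length for each $n$.

**Lemma 3.1.** *Let $F_n$ have $m(n)\le Cn$ input bits, where $m(n)$ is computable in time $\mathrm{poly}(n)$ and $\{(1^n,z):F_n(z)=1\}\in\mathrm{NP}$. Suppose $F_n$ is $(1/2-2^{-\beta n})$-hard for size $2^{\beta n}$ for all large $n$. Then some function in NP is $(1/2-2^{-\beta' m})$-hard for size $2^{\beta' m}$ at all large input lengths $m$, where $\beta'=\beta/(2C)$.*

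*Proof.* On $m$ bits, put $n=\lfloor m/C\rfloor\ge m/(2C)$ and apply $F_n$ to the first $m(n)$ bits. A predictor for this function gives an equally good predictor for $F_n$, by fixing the unused bits in the best way. ∎

We now come to the central lemma. A *test* is a Boolean function $A(y,r)$ of an $h\times q$ array $y$ and a uniform bit string $r$, monotone in $y$. Write $\varphi(y)=\Pr_r[A(y,r)=1]$. The *window* $W$ of width $w$ is the set of arrays all of whose row densities lie in $[1/2-w,1/2+w]$.

The entries of $y$ will be heavily correlated, so we cannot hope to know the mean of $\varphi(y)$. But the mean of an *affine* function of $y$ depends only on the means of the entries. We therefore modify the test so that its acceptance probability is affine on the window.

**Lemma 3.2 (Calibration).** *Let $0<p\le1/2$, $B\ge1$ and $0<w\le 1/(4B)$, and put*
$$T(y)=p\,\big(1+2B(\bar y-\tfrac12)\big).$$
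*Suppose a test $A$ satisfies the following conditions.*

1. *$\varphi(y)\ge p(1+2Bw)$ for all $y\in W$.*
2. *$\varphi(y')\le(1+\frac{B}{hq})\,\varphi(y)$ whenever $y,y'\in W$ and $y'$ is obtained from $y$ by raising one bit.*

*Then there is a test $A^*$, using $n$ additional random bits, such that for every $y\in W$ it accepts only when $A$ does, and*
$$T(y)\le\Pr[A^*\text{ accepts }y]\le T(y)+2^{-n}.$$
*If $A$ and the rational numbers $\varphi(y),p,B,w$ are computable in time $\mathrm{poly}(n)$, then so is $A^*$.*

*Proof.* Let $u$ be uniform in $\{0,\dots,2^n-1\}$, and consider the chain of tests
$$A_\tau(y,r,u)=A(y,r)\wedge[u<\tau],\qquad \tau=0,1,\dots,2^n .$$
Fix $y\in W$. Along the chain, the acceptance probability climbs from $0$ to $\varphi(y)$ in steps of at most $2^{-n}$. By condition 1, $0<T(y)\le\varphi(y)$. So the first test that reaches $T(y)$ overshoots it by at most $2^{-n}$. Its index is
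$$\tau(y)=\lceil 2^nT(y)/\varphi(y)\rceil .$$

We claim that $\tau$ is monotone on $W$. On $W$ we have $p/2\le T\le 3p/2$. Raising one bit adds $2Bp/(hq)$ to $T$, and hence multiplies $T$ by at least $1+4B/(3hq)$. By condition 2, the ratio $T/\varphi$ cannot decrease in such a step within $W$. Now let $y\le y'$ both lie in $W$, and pass from $y$ to $y'$ by raising one bit at a time. Every intermediate array lies in $W$, so $\tau(y)\le\tau(y')$.

Define $A^*$ as follows. If some row of $y$ has density below $1/2-w$, reject. Otherwise, if some row has density above $1/2+w$, accept. Otherwise $y\in W$, and we output $A_{\tau(y)}(y,r,u)$.

It remains to check monotonicity. Suppose $A^*$ accepts $(y,r,u)$ and $y\le y'$. No row of $y$ or $y'$ is below the window. If a row of $y'$ is above it, then $y'$ is accepted. If not, both arrays lie in $W$, and $y'$ is accepted because $A$ and $\tau$ are monotone. ∎

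We apply a calibrated test to a scheme $\Gamma$ of seed length $\ell\ge n$ as follows. Take the sampler of Theorem 2.6 with accuracy $\eta$, and a test $A^*$ on $h\times q$ arrays calibrated for $w=2\eta$. Take $hq$ copies of $\Gamma$ with disjoint sets of leaves, and call their outputs $g_{t,v}$. The scheme $A^*\circ\Gamma$ has seed $(\sigma,r,u)$ and output
$$g(\sigma,r,u)=A^*(y,r,u),\qquad\text{where } y_{t,v}=g_{t,v}(S_v(\sigma)).$$
All rows share the sampler seed $\sigma$. The new combiner is a composition of monotone functions, so it is monotone.

**Corollary 3.3.** *If $|\mathbb E g_{t,v}-1/2|\le\varepsilon\le\eta$ for all $t,v$, then $\Pr[y\notin W]\le h2^{-n}$ and*
$$|\mathbb E g-p|\le B\varepsilon+3hB\,2^{-n}.$$

*Proof.* The first claim follows by applying Theorem 2.6 to each row. Since each $S_v(\sigma)$ is uniform and $T$ is affine, $|\mathbb E_\sigma T(y)-p|\le 2pB\varepsilon\le B\varepsilon$. The acceptance probability of $A^*$ differs from $T(y)$ by at most $2^{-n}$ on $W$, and by at most $B+1$ elsewhere. Finally, $1+h(B+1)\le3hB$. ∎

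**Overview of the Constructions.** Two noisy copies of a mildly hard balanced function are nearly balanced, and they disagree on a $1/\mathrm{poly}(n)$ fraction of inputs. Section 4.1 increases this distance to $1/4$, using a constant number of calibrated majority tests. Section 4.2 applies a calibrated expander walk. This gives a rare event of known probability, which the two copies are very unlikely to share. Section 4.3 takes the OR of many such events. Each step multiplies the seed length by a constant.

## 4 Amplifying Hardness in NP

In this section we prove the following.

**Theorem 4.1.** *For every integer $c\ge1$ there is $C\ge12$ with the following property. Let $f=(f_n)\in\mathrm{NP}$ be balanced. Let $b=b(n)$ be an integer, computable in time $\mathrm{poly}(n)$, with $C\log n\le b\le n/12$ for large $n$. Then there are functions $F_n$ on $O(n^2/b)$ bits such that $\{(1^n,z):F_n(z)=1\}\in\mathrm{NP}$. For every large $n$ at which $f_n$ is $n^{-c}$-hard for size $2^{Cb}$, the function $F_n$ is $(1/2-2^{-b/8})$-hard for size $2^b$.*

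Taking $b=\lfloor\gamma n/C\rfloor$ and applying Lemma 3.1 gives the main theorem.

**Theorem 4.2.** *For all $c\ge1$ and $0<\gamma\le1$ there is $\gamma'>0$ with the following property. Suppose a balanced function in NP is $n^{-c}$-hard for size $2^{\gamma n}$ for all large $n$. Then some function in NP is $(1/2-2^{-\gamma'n})$-hard for size $2^{\gamma'n}$ for all large $n$.*

Fix $c$ for the rest of the section. Implicit constants may depend on it.

### 4.1 Small distance case

**Lemma 4.3.** *Let $\Gamma$ be an efficient scheme with seed length $n\le\ell=O(n)$. There is an efficient scheme $A^*\circ\Gamma$, with seed length between $n$ and $7\ell$, that has the following property. Let $2^{-n}\le\varepsilon\le n^{-c-3}$ and $\Delta\ge n^{-c-1}$. Suppose that, on two lists of leaf functions, the two outputs of every copy of $\Gamma$ are $(\varepsilon,\Delta)$-separated. Then the two outputs of $A^*\circ\Gamma$ are $\big(4n\varepsilon,\ \min\{1/4,\,n^{1/25}\Delta\}\big)$-separated.*

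**Outline.** Recursive majority increases the distance between balanced functions. We can afford about $\sqrt n$ independent positions in the sampled array, since each costs only $O(\log n)$ bits. A small additional chance of accepting leaves room to calibrate the mean back to $1/2$.

**Construction.** Use $h=1$, $\eta=n^{-c-3}$ and $w=2\eta$. Let $d$ be the largest integer with $3^d\le\sqrt n$. Let $\theta$ be the integer power of two in $[4nw,8nw)$.

The test $A$ picks $3^d$ independent uniform positions of $y$ and evaluates the depth-$d$ recursive majority-of-three on them. Call this bit $R$. It accepts if $R=1$, or if an independent coin of probability $\theta$ comes up. We calibrate with $p=1/2$ and $B=n$.

**Analysis.** We first check the hypotheses of Lemma 3.2. Clearly $4Bw\le1$. The probability $\varphi_0(y)=\Pr[R=1]$ is the $d$-fold iterate of $x\mapsto3x^2-2x^3$, evaluated at $\bar y$. This iterate fixes $1/2$, and its derivative on $[0,1]$ lies between $0$ and $(3/2)^d\le\sqrt n$. Thus $|\varphi_0-1/2|\le\sqrt n\,w$ on $W$, and there
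$$\varphi=\theta+(1-\theta)\varphi_0\ \ge\ \tfrac12+\tfrac\theta2-\sqrt n\,w\ \ge\ \tfrac12+nw .$$
This is condition 1. Raising a bit adds at most $\sqrt n/q\le n\varphi/q$ to $\varphi$, which is condition 2.

The value $\varphi(y)$ is a rational number computable in polynomial time, so the scheme is efficient. Its seed length is $5\ell+O(\sqrt n\log n)+n\le7\ell$. By Corollary 3.3, both output means are within $n\varepsilon+3n2^{-n}\le4n\varepsilon$ of $1/2$.

For $y\in W$, the output of $A^*$ differs from $R$ with probability at most
$$\theta+\varphi(y)-T(y)\le2\theta+2nw\le18nw. \tag{1}$$

Now let $y,y'$ be the arrays obtained from the two lists with the same $\sigma$. Except with probability $3\cdot2^{-n}$, both lie in $W$ and they disagree in at least a $\Delta-\eta\ge\Delta/2$ fraction of positions. Fix such a $\sigma$.

Call a distribution on pairs of bits *symmetric* if it is unchanged by complementing both bits. Let $\pi$ be the distribution of $(y_v,y'_v)$ for a uniform position $v$. We have
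$$|\pi_{10}-\pi_{01}|=|\bar y-\bar y'|\le2w,\qquad |\pi_{11}-\pi_{00}|=|\bar y+\bar y'-1|\le2w .$$
So $\pi$ is within statistical distance $2w$ of the symmetric distribution with the same disagreement probability. Replacing $\pi$ by that distribution at all $3^d$ positions changes any probability by at most $2\sqrt n\,w$.

Apply majority to three independent symmetric pairs, each with disagreement probability $x$. The resulting pair is symmetric. The identity $\mathrm{Maj}(a_1,a_2,a_3)=(a_1+a_2+a_3-a_1a_2a_3)/2$ on signs shows that its disagreement probability is
$$D(x)=\tfrac32x-\tfrac32x^2+x^3 .$$
The function $D$ is increasing, and $D(x)\ge\frac{10}9x$ for $x\le1/3$. Hence $d$ iterations give at least $\min\{1/3,(10/9)^dx\}$. Since $\frac12\log_3(10/9)>0.047$, we have $(10/9)^d\ge4n^{1/25}$.

Using (1) for both arrays, the two outputs disagree with probability at least
$$\min\{1/3,\ 2n^{1/25}\Delta\}-38nw-3\cdot2^{-n}\ \ge\ \min\{1/4,\ n^{1/25}\Delta\}.$$
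The last step uses $nw=2n^{-c-2}$ and $\Delta\ge n^{-c-1}$. This proves Lemma 4.3. ∎

### 4.2 From constant distance to a rare event

**Theorem 4.4.** *There is a constant $c_2$, depending on $c$, with the following property. For $1\le b\le n$, put $p=\frac12(0.48)^b$. There is an efficient scheme with seed length between $n$ and $c_2n$ and with at most $n^{c_2}$ leaves. If $2^{-n}\le\varepsilon\le n^{-c_2}$ and the two functions at each leaf are $(\varepsilon,n^{-c-1})$-separated, then its two outputs $g,g'$ satisfy*
$$|\mathbb E g-p|\le n^{c_2}\varepsilon,\qquad \mathbb E[gg']\le(0.4)^b+n^{c_2}\varepsilon .$$

**Outline.** An expander walk reads $b$ bits at a constant cost per bit. The probability that all of them equal 1 is known only up to a factor exponential in $b$. This is enough, since calibration asks only for a lower bound and for low sensitivity.

**Construction.**

**Step 1:** Start with the scheme that has one leaf and outputs its leaf function. Apply Lemma 4.3 a total of $25(c+1)$ times, and call the result $\Gamma$. It is efficient and has seed length $O(n)$.

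**Step 2:** Take a sampler for the seed of $\Gamma$ with $\eta=n^{-4}$, and put $w=2\eta$. It has $q\le n^\kappa$ samples for some integer constant $\kappa\ge2$. Fix a $(q,D,\lambda)$-expander with $\lambda=2^{-4\kappa}$ and constant $D$.

**Step 3:** On a $b\times q$ array, let $A$ take a random walk $v_1,\dots,v_b$ and accept if $y_{t,v_t}=1$ for every $t$. Calibrate $A$ with the given $p$ and with $B=n^2$. The final scheme is $A^*\circ\Gamma$.

*Size.* The walk uses $\log q+(b-1)\log D=O(n)$ bits, so the whole seed has $O(n)$ bits. There are polynomially many leaves. The number of accepting walks can be computed exactly by dynamic programming. Hence $\varphi(y)$, and with it the combiner, is computable in polynomial time.

**Analysis.** Again $4Bw\le1$. On $W$ every row has density at least $0.49$. Lemma 2.8(a) therefore gives $\varphi\ge(0.48)^b=2p$, which implies condition 1 of Lemma 3.2.

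For condition 2, take $r=\lceil\frac14\log n\rceil$. Then $\lambda^r\le n^{-\kappa}\le1/q$ and $16\cdot9^r\le144\,n^{0.8}\le n$. By Lemma 2.8(b), raising a bit multiplies $\varphi$ by at most $1+n/q\le1+B/(bq)$.

Choose $c_2$ so large that $\varepsilon'=(4n)^{25(c+1)}\varepsilon\le n^{-c-3}$. Then all applications of Lemma 4.3 are valid, and the two outputs of every copy of $\Gamma$ are $(\varepsilon',1/4)$-separated. Since $\varepsilon'\le\eta$, Corollary 3.3 gives
$$|\mathbb E g-p|\le n^2\varepsilon'+3n^32^{-n}\le4n^3\varepsilon' .$$

For each copy of $\Gamma$ we have
$$\mathbb E[g_{t,v}g'_{t,v}]=\tfrac12\big(\mathbb E g_{t,v}+\mathbb E g'_{t,v}-\Pr[g_{t,v}\ne g'_{t,v}]\big)\le\tfrac38+\varepsilon'.$$
So, except with probability $3b2^{-n}$, both arrays $y,y'$ lie in $W$ and every row of $y\wedge y'$ has density at most $0.38$. In that case $A^*$ can accept both arrays only if the walk stays on ones of $y\wedge y'$.

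Raise bits of $y\wedge y'$, if necessary, until every row has density in $[0.35,0.38]$. Lemma 2.8(a) then bounds the probability of such a walk by $(0.4)^b$. Thus $\mathbb E[gg']\le(0.4)^b+3b2^{-n}$. Enlarging $c_2$ if needed completes the proof of Theorem 4.4. ∎

### 4.3 From a rare event to an unpredictable bit

**Outline.** We take the OR of about $(\ln2)/p$ rare events. Once the leaves are made noisy, these events are independent *conditioned on the input*. The conditional probability of the OR is then essentially determined by a sum of many small terms, and pairwise independent seeds suffice to concentrate that sum.

**Construction.** Let $b$ be as in Theorem 4.1, where $C$ is sufficiently large in terms of $c,c_1,c_2$ and the running time of the scheme in Theorem 4.4. Compute an integer $N$ with $|Np-\ln2|\le p$. Then $N\le1/p\le2^{1.1b}$.

Take $N$ copies of that scheme with disjoint sets of leaves. Run them on pairwise independent uniform seeds $\sigma_1,\dots,\sigma_N$, generated from a seed $\sigma$ of $O(n)$ bits, and output the OR of the results. This scheme has at most $Nn^{c_2}\le2^{2b}$ leaves. Its combiner has circuit size $N\cdot\mathrm{poly}(n)\le2^{3b}$.

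Let $F_n(\sigma,\omega)$ be the function obtained from this scheme and $f_n$ by masking the queries as in Lemma 2.9(b). It has $O(n+n^2/b)=O(n^2/b)$ input bits.

**Proof of Theorem 4.1.** We first check membership in NP. The verifier guesses $j\in[N]$, and computes $\sigma_j$ and the polynomially many masked queries of copy $j$. It guesses an answer vector, together with a witness for each answer claimed to be 1. It accepts if the witnesses are valid and the combiner of copy $j$ accepts the vector. Any certified vector lies below the true one, and the true one can be certified. By monotonicity, the verifier can accept exactly when $F_n=1$.

Now suppose $f_n$ is $n^{-c}$-hard for size $2^{Cb}$. Apply Lemma 2.9 with $\delta=n^{-c}$ to obtain $\mu$ and $\tilde F$. Put $\varepsilon=2^{-3b}$, so that $2^{-n/4}\le\varepsilon\le n^{-c_2}$.

Consider two independent $\mu$-noisy copies of $f_n$. Each has expected mean within $\varepsilon/2$ of $1/2$. At a point $x$ they disagree with probability $\mu(x)(1-\mu(x)/2)\ge\mu(x)/2$, so their expected distance is at least $n^{-c}/2$. By Hoeffding's inequality, each of these three averages deviates from its expectation by more than $\varepsilon/2$ with probability at most $2\exp(-2^{n/2-1})$.

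Fix $j$, and draw two independent noisy copies at every leaf of copy $j$. By a union bound, with probability at least $1-\varepsilon$ all these pairs are $(\varepsilon,n^{-c-1})$-separated. Shifting both functions of a pair by a fixed mask preserves separation.

Fix $\omega$. Let $u_j$ be the probability, over the noise alone, that copy $j$ outputs 1. This is a function of $\sigma_j$. Its square is the probability that two independent choices of the noise both give output 1. Theorem 4.4 therefore yields
$$|\mathbb E u_j-p|\le\varepsilon_1,\qquad \mathbb E u_j^2\le(0.4)^b+\varepsilon_1,\qquad\text{where }\varepsilon_1=2n^{c_2}\varepsilon .$$
Since $N\varepsilon_1\le2^{1-b}$ and $N\le2/(0.48)^b$, we get
$$V:=\sum_j\mathbb E u_j^2\le2(5/6)^b+2^{1-b}.$$
The $u_j$ are pairwise independent, so their sum has variance at most $V$. Consequently,
$$\mathbb E_\sigma\Big|\sum_ju_j-\ln2\Big|\le\sqrt V+2^{1-b}+p. \tag{2}$$

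Different copies have independent noise. For a fixed input, the probability that $\tilde F=0$ is therefore $\prod_j(1-u_j)$. Since $|1-u-e^{-u}|\le u^2$ on $[0,1]$, this product is within $\sum_ju_j^2$ of $\exp(-\sum_ju_j)$. Together with (2), this gives
$$\mathbb E_\sigma\Big|\prod_j(1-u_j)-\frac12\Big|\le V+\sqrt V+2^{1-b}+p=O\big((5/6)^{b/2}\big).$$

This holds for every $\omega$. Hence no function of $(\sigma,\omega)$ agrees with $\tilde F$ with probability above $1/2+O((5/6)^{b/2})$. By Lemma 2.9(b), every circuit $P$ of size at most $2^b$ satisfies
$$\Pr[P=F_n]\le\tfrac12+O\big((5/6)^{b/2}\big)+2^{1-b}\le\tfrac12+2^{-b/8},$$
because $\frac12\log(6/5)>0.13$ and $b$ tends to infinity. ∎

**Remark 4.5.** The balance assumption can be dropped if the NP verifier may take $O(n)$ bits of advice. Given the number $a=|f_n^{-1}(0)|$, define $f'(x,0)=f_n(x)$ and $f'(x,1)=[x<a]$, reading $x$ as an integer. Then $f'$ is balanced, and it is $\delta/2$-hard whenever $f_n$ is $\delta$-hard for the same size.

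## 5 Constructing the Masks

We now prove Lemma 2.9. The masks are the queries of a Nisan–Wigderson generator [NW94]. As in [IW97], the description of the design is part of the input. This lets the verifier compute any one of exponentially many masks in polynomial time.

**Step 1** (Choosing a design): Let $L$ be the power of two in $[2n/b,4n/b)$. Use Fact 2.5 to generate pairwise independent uniform words $I_1,\dots,I_M\in[L]^n$. This takes $O(n\log L)$ bits.

**Step 2** (Reading a table): Choose a uniform table $Z\in\{0,1\}^{n\times L}$, and set
$$Y_i=\big(Z_{1,I_i(1)},\dots,Z_{n,I_i(n)}\big).$$

The seed $\omega$ consists of both choices, and has $O(nL)=O(n^2/b)$ bits.

Call the design *good* if any two words with different indices agree in fewer than $5b$ positions. A given pair violates this with probability at most $\binom n{5b}L^{-5b}\le(e/10)^{5b}\le2^{-5b}$. Since $M^2\le2^{4b}$, the design is good with probability at least $1-2^{-b}$.

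Put $\varepsilon=2^{-3b}$ and $c_1=8+4c_0$. Let $\mu$ be given by Theorem 2.4. Its guarantee covers all circuits of size at most $2^{8b}$. Let $Q(x,a)$ be such a circuit, where $a$ is one additional input bit, and let $\tilde f$ be a $\mu$-noisy copy of $f$. Then
$$\big|\mathbb E\,Q(x,f(x))-\mathbb E\,Q(x,\tilde f(x))\big|
=\tfrac14\Big|\mathbb E_x\,\mu(x)(-1)^{f(x)}\big((-1)^{Q(x,1)}-(-1)^{Q(x,0)}\big)\Big|\le\frac\varepsilon2. \tag{3}$$
Taking $Q(x,a)=a$ proves part (a).

For part (b), fix $\sigma$ and a good design. Replace $f$ by a noisy copy at one leaf at a time, and consider the step for leaf $i$. Fix the noisy copies already placed at other leaves, and all entries of $Z$ that $Y_i$ does not read. The query $x=X_i(\sigma)\oplus Y_i$ is uniform, and it determines the remaining $n$ entries of $Z$.

The answer at any other leaf now depends on fewer than $5b$ bits of $x$. It can therefore be computed from $x$ with $O(2^{5b})$ gates. Let $Q(x,a)$ test whether $P$ agrees with the combiner when the answer at leaf $i$ is $a$. This circuit has size
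$$2^b+2^{3b}+O(M2^{5b})+O(n)\le2^{8b}.$$
By (3), the step changes the probability of agreement by at most $\varepsilon/2$. Average over the fixed choices, sum over the leaves, and add the probability of a bad design. The total change is at most $M\varepsilon/2+2^{-b}\le2^{1-b}$. ∎

## 6 Open Problems

The masks are the only part of our input that can have superlinear length. For hardness against a general size $s$, they cost $O(n^2/\log s)$ bits, so our gain over earlier methods is confined to nearly exponential $s$. Can one reach advantage $s^{-\Omega(1)}$ in NP with input length $O(n)$ for every $s$?

Our reduction hardwires many values of $f$. We do not know whether exponentially small advantage can be achieved from a hardness assumption against uniform algorithms.

Finally, calibration inspects the array being tested, so it does not give a PRG for combinatorial rectangles. It would be interesting to find other uses of such generators where calibration can replace them.

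## Appendix A: Proof of the Expander Walk Lemma

We prove Lemma 2.8. As in [AFWZ95, BDS12], the idea is to show inductively that the surviving walks remain well spread.

Let $G$ be the normalized adjacency matrix. View the row $y_t$ as a function on $[q]$, and write $\|u\|=(\mathbb E u^2)^{1/2}$. Call a nonnegative function $u$ on $[q]$ *flat* if $\|u-\mathbb E u\|\le\mathbb E u/50$.

**Claim A.1.** *Let $u$ be flat, and let $z:[q]\to\{0,1\}$ have density $d\ge0.35$. Then $u'=G(zu)$ is flat and $|\mathbb E u'-d\,\mathbb E u|\le0.01\,\mathbb E u$. In particular, $\mathbb E u'\ge\mathbb E u/3$.*

*Proof.* The matrix $G$ preserves means. By Cauchy–Schwarz,
$$|\mathbb E u'-d\,\mathbb E u|=\big|\mathbb E[(z-d)(u-\mathbb E u)]\big|\le\tfrac12\cdot\tfrac1{50}\,\mathbb E u .$$
Also,
$$\|u'-\mathbb E u'\|\le\lambda\|zu\|\le1.02\,\lambda\,\mathbb E u\le3.06\,\lambda\,\mathbb E u'\le\mathbb E u'/50.\qquad∎$$

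Condition on $v_t=v$. Let $\alpha_t(v)$ be the probability that all earlier steps land on ones, and $\beta_t(v)$ the probability that all later steps do. By reversibility and the Markov property,
$$\alpha_1=\beta_b=1,\qquad\alpha_{t+1}=G(y_t\alpha_t),\qquad\beta_{t-1}=G(y_t\beta_t),\qquad\varphi(y)=\mathbb E[\alpha_ty_t\beta_t].$$
By Claim A.1, every $\alpha_t$ and $\beta_t$ is flat. Applying the claim successively to the $b$ rows proves part (a).

For part (b), split each of $\alpha_t$ and $\beta_t$ into its mean and a remainder. Flatness and Cauchy–Schwarz give
$$\varphi(y)\ge\Big(0.35-\frac2{50}-\frac1{2500}\Big)\mathbb E\alpha_t\,\mathbb E\beta_t\ge\tfrac14\,\mathbb E\alpha_t\,\mathbb E\beta_t. \tag{4}$$

Every entry of $G^r$ is at most $1/q+\lambda^r\le2/q$. If $t>r$, dropping the last $r$ constraints gives the pointwise bound
$$\alpha_t\le G^r\alpha_{t-r}\le2\,\mathbb E\alpha_{t-r}\le2\cdot3^r\,\mathbb E\alpha_t .$$
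If $t\le r$, the same conclusion follows from $\alpha_t\le1\le3^r\,\mathbb E\alpha_t$. Symmetrically, $\beta_t\le2\cdot3^r\,\mathbb E\beta_t$.

Neither $\alpha_t$ nor $\beta_t$ depends on row $t$. So raising the bit $y_{t,v}$ increases $\varphi$ by exactly $\alpha_t(v)\beta_t(v)/q$. By the pointwise bounds and (4), this is at most $16\cdot9^r\varphi(y)/q$. ∎
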